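\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\coker}{coker}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Jumping curves and Hamiltonian loops of zero Hofer length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a closed symplectic manifold a non-contractible loop of Hamiltonian diffeomorphisms can be homotopic to loops of arbitrarily small Hofer length. Thus Hofer's pseudo-metric on the universal cover of the Hamiltonian group can be degenerate, which answers a question going back to Polterovich. There are simply connected examples in every even dimension from six on, and every closed symplectic six-manifold with rational symplectic class has a blow-up which is an example. We also disprove, in dimension four, the conjecture of Lalonde and Savelyev that small Hofer balls contract in the Hamiltonian group. Lastly we show that Gromov's lower bound for the curvature of non-trivial unitary bundles fails for Hamiltonian fibrations, over every closed oriented base of dimension at least two. The examples come from jumps of the splitting type of rank two bundles on $\CP^1$, and are detected by associativity of the quantum product.
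\end{abstract}
\maketitle

\section{Introduction}

One way to bound the curvature of a bundle from below is to restrict the bundle to $2$-spheres. Gromov \cite{Gromov} proved that a non-trivial Hermitian vector bundle over a closed simply connected manifold does not admit connections of arbitrarily small curvature. Savelyev \cite{Savelyev} approached this theorem through \emph{jumping curves}, which are spheres on which the connection induces a non-trivial Birkhoff--Grothendieck splitting, and which he finds by means of the Yang--Mills flow over $S^2$.

The same problem makes sense when the unitary group is replaced by the group $\Ham(M)$ of Hamiltonian diffeomorphisms of a closed symplectic manifold, with the Hofer norm $\osc H=\max H-\min H$ on its Lie algebra; see \cite{PolK,Entov,SavK}. The first case is that of the base $S^2$. A fibration is then a class $\gamma\in\pi_1\Ham(M)$, and Polterovich \cite{PolK,PolBook} showed that its least curvature is measured by
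\[
\ell(\gamma)=\inf\int_0^1\osc H_t\,dt,
\]
where $H_t$ runs over the Hamiltonians generating loops in the class $\gamma$. So the analogue of Gromov's theorem would say that $\ell(\gamma)>0$ for $\gamma\neq0$. Hofer's metric on $\Ham(M)$ is non-degenerate \cite{Hofer,LMenergy}, so this is the same as non-degeneracy of the Hofer pseudo-metric on the universal cover of $\Ham(M)$.

Positive lower bounds for $\ell$ are known in many cases, mostly through the Seidel representation \cite{SeidelPi1}. On open Liouville manifolds $\ell$ vanishes, by rescaling. For closed manifolds the question has, to our knowledge, remained open; see \cite[Section 7.3]{PolBook} and the survey \cite{McDuff}.

\begin{theorem}\label{thm.main}
In every even dimension $\geq6$ there is a closed, simply connected symplectic manifold $M$ with a class $\gamma\in\pi_1\Ham(M)$ of infinite order such that $\ell(\gamma)=0$. Moreover, every closed symplectic $6$-manifold with rational symplectic class has an iterated symplectic blow-up which carries such a class.
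\end{theorem}

This is a case of a theorem about all homotopy groups. Call a class in $\pi_k\Ham(M)$ \emph{Hofer-null} if it has smooth based representatives $S^k\to\Ham(M)$ whose derivative is everywhere as small as we please in the Hofer norm. These classes form a subgroup, since the norm is invariant under conjugation. For $k=1$ they satisfy $\ell=0$.

Let $(Y,\omega_Y)$ be a closed connected symplectic manifold with $[\omega_Y]$ rational. Let $B\subset Y$ be a closed connected symplectic submanifold of real codimension $4$ with trivial symplectic normal bundle. For $d\geq3$, let $M_d(Y,B)$ be the blow-up of $Y$ along $d$ parallel copies of $B$, with sizes
\[
(d-1)\delta,\ \delta,\ \dots,\ \delta .
\]
Here $\delta>0$ is any sufficiently small number for which $[\omega_Y]/\delta$ is integral. The symplectic form is specified in Section \ref{sec.proofs}.

\begin{theorem}\label{thm.rank}
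For every $k\geq1$, the group of Hofer-null classes in $\pi_k\Ham(M_d(Y,B))$ has rank at least the Betti number $b_{2d-4-k}(B)$.
\end{theorem}

For instance, let $X$ be $\CP^2$ blown up with sizes $2\delta,\delta,\delta$, and let $\Sigma$ be a surface of genus $g$ and area $1$. Then $\ell$ vanishes on a subgroup $\mathbb Z^{2g}\subset\pi_1\Ham(X\times\Sigma)$.

Here is how jumping curves enter. The extensions
\[
0\to\cO(-d)\to V_\xi\to\cO\to0
\]
on $\CP^1$ are parametrized by $\xi\in H^1(\cO(-d))\cong\C^{d-1}$. This is the space of unstable directions of the Yang--Mills functional at the split connection \cite{AB}. At $\xi=0$ the splitting type jumps, and the surface of local splittings of $V_\xi$ acquires a rational curve $E$ of self-intersection $-d$. We arrange that the class of $E$ has zero area. Then the surfaces form a Hamiltonian fibration over $\xi\neq0$ only, but a positivity argument shows that its curvature stays bounded as $\xi\to0$. Small spheres around the origin therefore give fibrations of small curvature. Letting $\xi$ vary along $B$ lowers the dimension of the base sphere.

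The main work is to show that these fibrations are non-trivial. They are smoothly trivial, so topology does not detect them. If one of them were symplectically trivial, we could cap it off to a closed family in which the jumping curves $E$ have a non-zero count. We show that this contradicts associativity of the quantum product.

Our manifolds are never monotone. We do not decide whether $\ell$ can be degenerate on a monotone manifold, or in dimension four.

\subsection{Small balls in Hofer's metric}
Lalonde and Savelyev \cite{LS} conjectured that for every closed $M$ a sufficiently small Hofer ball about the identity is contractible, or at least contracts inside $\Ham(M)$. As usual $\Ham(M)$ has the $C^\infty$ topology. Both forms of the conjecture fail in dimension four.

\begin{theorem}\label{thm.balls}
Let $Y$ be a closed connected symplectic $4$-manifold with rational symplectic class, and let $M=M_3(Y,\mathrm{pt})$ be its blow-up with sizes $2\delta,\delta,\delta$. There is a class of infinite order in $\pi_2\Ham(M)$ which is represented in every Hofer ball about the identity.
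\end{theorem}

\subsection{Gromov norm}
Let $Q\to W$ be a fibration with closed symplectic fibres over a Riemannian manifold $(W,g)$. A \emph{Hamiltonian connection} is given by a closed $2$-form $\Omega$ on $Q$ extending the forms on the fibres. Its horizontal spaces are the $\Omega$-orthogonal complements of the fibres. Its curvature on $u,u'\in T_sW$ is the function $R_\Omega(u,u')=\Omega(u^h,u'^h)$ on the fibre over $s$, where $u^h$ is the horizontal lift. Set
\[
|R_\Omega|_g=\sup_{|u\wedge u'|_g=1}\osc R_\Omega(u,u').
\]

\begin{theorem}\label{thm.karea}
Let $(W,g)$ be a closed connected oriented manifold of dimension $n\geq2$. There is a Hamiltonian fibration over $W$, non-trivial as a symplectic fibration, for which
\[
\inf_\Omega|R_\Omega|_g=0 .
\]
The fibre is closed, of dimension $4$ if $n$ is odd and of dimension $6$ if $n$ is even.
\end{theorem}

\section{Acknowledgements}
The link between jumps of splitting type and the Gromov norm is taken from \cite{Savelyev}. Spheres of symplectic structures obtained by deforming away a rational curve of negative self-intersection are due to Kronheimer \cite{Kronheimer}. For rational ruled surfaces and their one-point blow-ups, the resulting homotopy classes of symplectomorphisms appear in the work of Abreu and McDuff \cite{AM} and of Pinsonnault \cite{Pinsonnault}. Counts of curves in families were applied to symplectomorphism groups, including those of products, by L\^e and Ono \cite{LeOno} and by Buse \cite{Buse}. The use of the quantum product to detect a smoothly trivial symplectic monodromy goes back to Seidel's work on squared Dehn twists \cite{SeidelDehn}. What is added here is the curvature estimate of Proposition \ref{prop.null} and the detection argument of Proposition \ref{prop.essential}.

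\section{Preliminaries}
We list the known results that will be used. Cohomology has real coefficients.

The first three concern fibrations. For (F1) and (F2) see \cite[Chapter 6]{MS}, and for (F1) also \cite[Chapter 9]{PolBook}.

\smallskip\noindent
(F1) Let $\Omega$ be a Hamiltonian connection, and let $l_\sigma(t)$ be a smooth one-parameter family of based loops in the base. The holonomies along the $l_\sigma$ form a Hamiltonian isotopy. Its generating function at time $\sigma$ has oscillation at most $\int_0^1\osc R_\Omega(\partial_\sigma l,\partial_tl)\,dt$.

In particular, sweep out $S^{k+1}$ by a fixed family of based loops parametrized by $S^k$. A connection over $S^{k+1}$ with fibre $M$ then gives a holonomy map $S^k\to\Ham(M)$, whose derivative is bounded in the Hofer norm by a constant times $|R_\Omega|$. This map represents the clutching class of the fibration. The map $\pi_k\Ham(M)\to\pi_k\Symp(M)$ is injective for $k\geq1$.

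\smallskip\noindent
(F2) (Thurston.) Let $P\to T$ be a smooth bundle with closed fibres over a closed K\"ahler manifold. Suppose the fibres carry smoothly varying symplectic forms, whose classes are the restrictions of one class on $P$. Then these forms extend to a closed form $\Theta$ on $P$. Suppose also that $J$ is an almost complex structure on $P$, tamed along the fibres, for which the projection is holomorphic. Then $\Theta+K\omega_T$ tames $J$ for large $K$.

\smallskip\noindent
(F3) (Lalonde--McDuff \cite{LMfibre}.) For a Hamiltonian fibration over a sphere, restriction from the cohomology of the total space to that of the fibre is surjective.

\smallskip
We also use the genus zero Gromov--Witten invariants $\langle x_1,x_2,x_3\rangle_A$ of a closed symplectic manifold $P$ with a tame almost complex structure $J$; see \cite{FO,HS,Hirschi}. Define $(x_1*x_2)_A$ by $\int_P(x_1*x_2)_A\,x_3=\langle x_1,x_2,x_3\rangle_A$, so that $(x_1*x_2)_0$ is the cup product.

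\smallskip\noindent
(Q1) If $x_1$ has degree two, $A\neq0$ and $x_1(A)=0$, then $\langle x_1,x_2,x_3\rangle_A=0$. This follows from the divisor axiom. If $x_2,x_3$ have even degree, then
\[
\Phi_A(x_1,x_2,x_3,x_4)=\sum_{A'+A''=A}\int_P(x_1*x_2)_{A'}\,(x_3*x_4)_{A''}
\]
is symmetric in $x_2$ and $x_3$. This is associativity.

\smallskip\noindent
(Q2) The virtual fundamental class is the ordinary one where the moduli space is regular. We use this in the following form. Let $O\subset P$ be open and $A\neq0$. Suppose that every genus zero stable map of class $A$ meeting $O$ is an embedded sphere in $O$ whose linearized operator is surjective. Let $\mathcal M$ be the oriented manifold of these spheres. For a form $x$ on $P$, let $\hat x$ be the form on $\mathcal M$ obtained by integrating $x$ over the spheres. If $x_1$ is represented by a form with compact support in $O$, then
\[
\langle x_1,x_2,x_3\rangle_A=\int_{\mathcal M}\hat x_1\hat x_2\hat x_3 .
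\]
In particular the invariant is zero if no stable map of class $A$ meets $O$.

\section{Proofs}\label{sec.proofs}
We begin with the local model. Fix $d\geq3$ and distinct lines $l_1,\dots,l_{d-1}$ through the origin of $\C^2$. For each $i$ choose unitary coordinates $(x_i,y_i)$ with $l_i=\{y_i=0\}$. The blow-up of the origin is the total space of $\cO(-1)\to\CP^1$, and the $l_i$ are fibres of it. For $\xi\in\C^{d-1}$, let $p_i(\xi)$ be the point $x_i=\xi_i$ of the fibre $l_i$.

Let $\cX$ be the blow-up of $\cO(-1)\times\C^{d-1}$ along the disjoint graphs of the $p_i$. The projection $\cX\to\C^{d-1}$ is a holomorphic submersion. Write $X_\xi$ for its fibres and $z:\cX\to\C^2$ for the blow-down map. From now on we restrict $\cX$ to the closed unit ball $\Delta\subset\C^{d-1}$. The region $|z|\geq2$ is a product, with coordinates $(z,\xi)$. Extend this to a smooth trivialization $\cX\cong X\times\Delta$. For $u\in T\Delta$, let $\tilde u$ be the lift given by the trivialization.

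The group $H_2(X)$ has a basis $G_0,\dots,G_{d-1}$ with $G_i\cdot G_j=-\delta_{ij}$. Here $G_0$ is the total transform of the zero section, and $G_i$ is the exceptional curve over $p_i$ for $i\geq1$. Put
\[
E=G_0-G_1-\dots-G_{d-1}.
\]

\begin{lemma}\label{lem.curves}
The compact irreducible curves of $X_\xi$ are $G_1,\dots,G_{d-1}$ and one smooth rational curve of class $G_0-\sum_{\xi_i=0}G_i$. For $\xi=0$ this last curve has class $E$ and normal bundle $\cO(-d)$. The first order obstruction to moving it into nearby fibres is a complex linear isomorphism $T_0\Delta\to H^1(\cO(-d))$.
\end{lemma}

\begin{proof}
A compact curve is contracted by $z$. So it is exceptional or it is the strict transform of the zero section, which gives the first statement.

Consider the sequence $0\to\cO(-d)\to\cO(-1)\to\bigoplus l_i\to0$ given by evaluation in the fibres $l_i$. As $\cO(-1)$ has no cohomology, the connecting map $\partial:\bigoplus l_i\to H^1(\cO(-d))$ is an isomorphism. Local deformations of $E$ into $X_\xi$ are the strict transforms of local sections of $\cO(-1)$ through the points $p_i(\xi)$. These form a torsor under $\cO(-d)$ with class $\partial\xi$, namely the torsor of splittings of the extension with that class. So the obstruction is $\pm\partial$.
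\end{proof}

\begin{lemma}\label{lem.forms}
There are constants $r\geq2$ and $C$, and closed $2$-forms $\Omega_\epsilon=\Omega_0+\epsilon\Omega'$ on $\cX$ for $0\leq\epsilon\leq1$, with the following properties.
\begin{enumerate}
\item $\Omega_\epsilon=z^*\omega_{\mathrm{st}}$ where $|z|\geq2r$.
\item On $X_\xi$ the form $\Omega_\epsilon$ is a semipositive $(1,1)$-form. It is K\"ahler unless $\epsilon=0$ and $\xi=0$.
\item $\Omega_0(G_0)=d-1$ and $\Omega_0(G_i)=1$ for $i\geq1$. In particular $\Omega_0(E)=0$.
\item For vertical $v$ put $|v|_\epsilon^2=\Omega_\epsilon(v,iv)$. Then for $u,u'\in T\Delta$,
\[
|\Omega_\epsilon(v,\tilde u)|\leq C|v|_\epsilon|u|,\qquad
|\Omega_\epsilon(\tilde u,\tilde u')|\leq C|u||u'| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi_0:\cX\to\CP^1$ be the projection of $\cO(-1)$, and let
\[
\Psi_i=[\,y_i:x_i(x_i-\xi_i)\,],\qquad 1\leq i\leq d-1 .
\]
In the chart $y_i=x_it$ of $\cO(-1)$ we have $\Psi_i=[t:x_i-\xi_i]$. This is the pencil of local coordinates at $p_i$, and it is resolved by blowing up $p_i$. In the other chart $\Psi_i$ is regular. So $\Psi_i:\cX\to\CP^1$ is holomorphic, and $(z,\Psi_0,\dots,\Psi_{d-1})$ embeds every $X_\xi$.

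If $\xi_j\neq0$ for some $j$, then $\Psi_0$ can be omitted from this embedding. Indeed it is a holomorphic function of $(z,\Psi_j)$ near $z=0$, and of $z$ elsewhere.

Let $\omega_{FS}$ have area one, and put
\[
\Theta_\epsilon=z^*\omega_{\mathrm{st}}+\sum_{i\geq1}\Psi_i^*\omega_{FS}+\epsilon\Psi_0^*\omega_{FS}.
\]
This form satisfies (2). It satisfies (3), because $\Psi_i$ has degree one on $G_0$ and $G_i$ and degree zero on the other $G_j$.

On $|z|\geq2$ we have $\Theta_\epsilon=z^*\omega_{\mathrm{st}}+\frac{i}{2\pi}\partial\bar\partial\phi_\epsilon$, where
\[
\phi_\epsilon=\sum_{i\geq1}\log\bigl(|y_i|^2+|x_i(x_i-\xi_i)|^2\bigr)+\epsilon\log|z|^2 .
\]
In this region $|y_i|+|x_i(x_i-\xi_i)|$ is at least a positive constant times $1+|x_i|$. So the first derivatives of $\phi_\epsilon$ in $z$ are bounded, and $\phi_\epsilon=O(\log|z|)$. Let $\chi$ be a cutoff function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define $\Omega_\epsilon$ by replacing $\phi_\epsilon$ with $\chi(|z|/r)\phi_\epsilon$. Along the fibres, the terms involving derivatives of $\chi$ are $O(1/r)$, and the remaining terms are at least $\omega_{\mathrm{st}}$. So (1), (2) and (3) hold for large $r$.

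The second inequality in (4) holds by compactness and (1). The first is trivial on $|z|\geq2r$. It holds on $r\leq|z|\leq2r$, because there the forms are uniformly positive on the fibres. On $|z|\leq r$ the form $\Omega_\epsilon=\Theta_\epsilon$ is a semipositive $(1,1)$-form \emph{on the total space}. The Cauchy--Schwarz inequality then gives
\[
|\Omega_\epsilon(v,\tilde u)|^2\leq\Omega_\epsilon(v,iv)\,\Omega_\epsilon(\tilde u,i\tilde u)\leq C^2|v|_\epsilon^2|u|^2. \qedhere
\]
\end{proof}

Over $\Delta\setminus\{0\}$ the form $\Omega_0$ defines a connection. Write its horizontal lifts as $u^h=\tilde u+v$ with $v$ vertical. From $\Omega_0(u^h,iv)=0$ and (4) we get $|v|_0\leq C|u|$. Hence
\begin{equation}\label{eq.bounded}
|\Omega_0(u^h,u'^h)|=|\Omega_0(u^h,\tilde u')|\leq(C+C^2)|u||u'| .
\end{equation}
So the curvature is bounded, although the fibration degenerates at $\xi=0$.

We now define $M=M_d(Y,B)$. Replace $\omega_Y$ by the integral form $\omega_Y/\delta$, and let $\omega_B$ be its restriction to $B$. For small $\delta$, the symplectic neighbourhood theorem gives a neighbourhood $\{|z|<2r+3\}\times B$ of $B$ with the form $\omega_{\mathrm{st}}+\omega_B$. Replace its first factor by the corresponding part of $X$. The result is the smooth manifold $M$. We call the inserted piece the \emph{tube}, and its subset $|z|\leq2r$ the \emph{core}.

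Let $S$ be a manifold and $h:S\times B\to\Delta$ a smooth map. Define a closed $2$-form $\Omega_\epsilon(h)$ on $M\times S$ by
\[
\Omega_\epsilon(h)=(\mathrm{id}_X\times h)^*\Omega_\epsilon+\omega_B\ \text{ on the tube},\qquad
\Omega_\epsilon(h)=\omega_Y\ \text{ outside the core}.
\]
Fix $\xi^0\in S^{2d-3}=\partial\Delta$ with all coordinates non-zero. Then $X_{\xi^0}$ is the blow-up of $\C^2$ at $d$ distinct points. The symplectic form of $M$ is $\omega_M=\Omega_0(\xi^0)$, up to the factor $\delta$. Its class is integral. For $0<\rho\leq1$, parallel transport along the ray through $\xi^0$ identifies $(M,\Omega_0(\rho\xi^0))$ with $(M,\omega_M)$.

Fix $k\geq1$, and let $\Pi=\pi_{k+1}(\Map(B,S^{2d-3}),\xi^0)$. An element of $\Pi$ is represented by a smooth map
\[
f:S^{k+1}\times B\to S^{2d-3},\qquad f(s_0,\cdot)=\xi^0 .
\]
Pulling back the generator of $H^{2d-3}(S^{2d-3})$ and integrating over $S^{k+1}$ defines a homomorphism
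\[
\deg:\Pi\to H^{2d-4-k}(B).
\]

\begin{proposition}\label{prop.null}
For small $\rho>0$, the form $\Omega_0(\rho f)$ makes $M\times S^{k+1}$ a Hamiltonian fibration $Q_\rho(f)$ over $S^{k+1}$, with curvature $O(\rho^2)$. Its clutching class $\gamma(f)\in\pi_k\Ham(M)$ is independent of $\rho$ and is Hofer-null. The map $\gamma:\Pi\to\pi_k\Ham(M)$ is a homomorphism.
\end{proposition}

\begin{proof}
Outside the core the form is a product and the curvature is zero. In the tube, split the tangent space into $TX$ and its orthogonal complement, and identify the latter with $TB\oplus TS^{k+1}$. On the complement the form is $\omega_B+\kappa$, where $\kappa$ is the pull-back by $\rho f$ of the curvature of $\Omega_0$. By \eqref{eq.bounded}, $\kappa=O(\rho^2)$ uniformly.

So for small $\rho$ the form is non-degenerate on $TX\oplus TB$. The horizontal lift of a unit vector $w\in TS^{k+1}$ is $w+u$, with $u\in TB$ and $u=O(\rho^2)$. The curvature is
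\[
\omega_B(u,u')+\kappa(w+u,w'+u')=O(\rho^2).
\]

The fibre over $s_0$ has been identified with $(M,\omega_M)$. The holonomy maps $S^k\to\Ham(M)$ of (F1) depend smoothly on $\rho>0$, so they are homotopic. Their derivatives are $O(\rho^2)$ in the Hofer norm. So $\gamma(f)$ is Hofer-null.

The same construction applies to a homotopy of maps $f$, for $\rho$ small enough. It takes a sum in $\Pi$ to the fibre connected sum of fibrations. So $\gamma$ is a well defined homomorphism.
\end{proof}

\begin{proposition}\label{prop.essential}
If $\gamma(f)=0$, then $\deg f=0$.
\end{proposition}

\begin{proof}
Put $m=k+2\geq3$. Extend $f$ to a map $\bar f:D^m\times B\to\Delta$ which is transverse to $0$ and radially constant near $\partial D^m$. Its zero set $Z_0$ is a closed oriented manifold. By Stokes' theorem,
\[
\int_{Z_0}\beta=\pm\int_B\deg f\cup\beta\qquad\text{for }\beta\in H^*(B).
\]
So we fix $\beta$ of degree $\dim Z_0$, and must show that $\int_{Z_0}\beta=0$.

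\smallskip
\emph{Step 1: almost complex structures over the disc.}
For $s\in D^m$ let $\omega_s^\epsilon$ be the restriction of $\Omega_\epsilon(\rho\bar f)$ to $M\times\{s\}$. Choose $J_B$ compatible with $\omega_B$. On the tube, at points over $b\in B$, let $J_s$ be the direct sum of $J_B$ and the complex structure of $X_{\rho\bar f(s,b)}$, using the trivialization of $\cX$. For $|z|\geq2$ this is $i\oplus J_B$. Extend it over the rest of $M$ by a fixed structure compatible with $\omega_Y$.

Let $v\in TX$ and $u\in TB$. By Lemma \ref{lem.forms}(4) there is a constant $C_1$, independent of $\rho$ and $\epsilon$, such that
\[
\omega_s^\epsilon(v+u,J_s(v+u))\geq|v|_\epsilon^2-C_1\rho|v|_\epsilon|u|-C_1\rho^2|u|^2+|u|^2 .
\]
Fix $\rho$ so small that Proposition \ref{prop.null} applies and
\begin{equation}\label{eq.tame}
\omega_s^\epsilon(v+u,J_s(v+u))\geq\tfrac12\bigl(|v|_\epsilon^2+|u|^2\bigr),\qquad0\leq\epsilon\leq1 .
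\end{equation}
Then $\omega_s^\epsilon$ tames $J_s$ for $\epsilon>0$. The form $\omega_s^0$ is non-negative on $J_s$-complex lines, and it tames $J_s$ for $s$ near $\partial D^m$.

\smallskip
\emph{Step 2: a closed symplectic manifold.}
Since $\gamma(f)=0$, the fibration $Q_\rho(f)$ is symplectically trivial. Use a trivialization to glue $N_-=M\times D^m$ to a copy $N_+$ of $(M,\omega_M)\times D^m$. We get a smooth bundle $N\to S^m$ with closed forms $\omega_s^0$ on its fibres, symplectic in $N_+$. The space of tame almost complex structures is contractible, so $J_s$ extends to an $\omega_s^0$-tame family in $N_+$.

Every $x\in H^2(M)$ extends to $N$. For $m\geq4$ this is immediate from the Wang sequence. For $m=3$ the obstruction is $\theta x\in H^0(M)$, where $\theta$ is the Wang derivation. If $j$ is least with $x^j=0$, then $0=\theta(x^j)=jx^{j-1}\theta x$, and so $\theta x=0$.

Consequently the closed form $\Omega_1(\rho\bar f)-\Omega_0(\rho\bar f)$ on $N_-$ extends to a closed form on $N$. Adding $\epsilon$ times this extension to $\omega_s^0$ defines $\omega_s^\epsilon$ for all $s\in S^m$. Fix $\epsilon>0$ so small that $\omega_s^\epsilon$ tames $J_s$ in $N_+$, and hence everywhere. Now $N$ is a Hamiltonian fibration over $S^m$. By (F3), every cohomology class of $M$ extends to $N$.

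Choose a smooth map $q:T^m\to S^m$ which is a diffeomorphism over a neighbourhood of the disc under $N_-$. Let
\[
P=q^*N\times T^m\longrightarrow T^m\times T^m .
\]
Give the base a flat K\"ahler structure. Choose an Ehresmann connection on $P$ which is the product connection on $P_-=M\times D^m\times T^m$. Define $J$ to be $J_s$ on the fibres, and the lift of the complex structure of the torus on the horizontal spaces. By (F2), $P$ has a symplectic form taming $J$.

Let $O$ be the interior of $P_-$. The tube in $P_-$ projects holomorphically to
\[
U=D^m\times B\times T^m,
\]
and the fibres of this projection are surfaces $X_\xi$. Those with $\xi=0$ lie over $Z=Z_0\times T^m$.

We regard classes in $H_2(X)$ as classes in $H_2(P)$. We also write $G_i$ for the class in $H^2(M)$ dual to $G_i\times B$, which is supported in the core. All cohomology classes of $M$ are extended to $N$ and pulled back to $P$. The \emph{area} of a class in $H_2(P)$ will mean the value on it of the extension of $[\omega_M]$.

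\smallskip
\emph{Step 3: the holomorphic spheres of area at most one.}
Every genus zero stable map to $P$ lies in one fibre $M$, since the base is a torus. Its area is the integral of $\omega_s^0$ over it, and is a non-negative integer.

A non-constant sphere of area zero lies in $P_-$. By \eqref{eq.tame} it lies in one surface $X_\xi$. By Lemmas \ref{lem.curves} and \ref{lem.forms}(3), we then have $\xi=0$, and the sphere covers the curve $E$. Thus:

\smallskip\noindent
(a) \emph{A non-constant stable map of area zero covers a copy of $E$ over a point of $Z$. Its class is $jE$ for some $j\geq1$.}

\smallskip
Next consider a stable map in $P_-$ whose class is a non-zero $A'\in H_2(X)$ of area at most one. Some $G_i$ is non-zero on $A'$, so the map meets the core. Suppose it reached $|z|=2r+2$. Then its projection to $\C^2$ would contain a holomorphic curve through a point with $|z|=2r+1$, proper in the unit ball about that point. By Lelong's inequality this curve has area at least $\pi>1$, which is impossible.

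So the map lies in the tube. Pairing with the $G_i$ shows that its class in the tube has $X$-component $A'$. Comparing areas, its projection to $B$ has area zero, and so is constant. Thus:

\smallskip\noindent
(b) \emph{Such a stable map lies in one surface $X_\xi$, and has class $A'$ there.}

\smallskip
Put
\[
e=G_1,\qquad A=E+e=G_0-G_2-\dots-G_{d-1}.
\]
Both classes have area one, and $E\cdot e=1$. From (b) and Lemma \ref{lem.curves} we read off the following.

\smallskip\noindent
(c) \emph{For $j\geq2$, no stable map of class $A-jE$ meets $O$.} Indeed the coefficient of $G_0$ is negative.

\smallskip\noindent
(d) \emph{No stable map of class $A$ meets $O_0=M\times D_0\times T^m$}, where $D_0\subset D^m$ is a small open disc near $s_0$. Indeed all coordinates of $\bar f$ are non-zero on $D_0\times B$. So the compact curves there are $G_0,\dots,G_{d-1}$, whereas $G_2$ has coefficient $-1$ in $A$. This is where $d\geq3$ is used.

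\smallskip\noindent
(e) \emph{The stable maps of class $e$ in $O$ are the embedded spheres $G_1$, one over each interior point of $U$. The stable maps of class $E$ in $P$ are the embedded spheres $E$, one over each point of $Z$.}

\smallskip
We check that the spheres in (e) are regular. Let $\varphi$ be one of them, lying in $X_\xi$ over $p\in U$. Its linearized operator $D_\varphi$ preserves $\varphi^*TX_\xi$ and is the Dolbeault operator there. On the quotient, which is the trivial bundle with fibre $T_pU$, it is the standard $\bar\partial$. So there is an exact sequence
\[
0\to H^0(\varphi^*TX_\xi)\to\ker D_\varphi\to T_pU\to H^1(\varphi^*TX_\xi)\to\coker D_\varphi\to0 .
\]
For $e$ the group $H^1$ is $H^1(\cO(-1))=0$. For $E$ it is $H^1(\cO(-d))$, and the map into it is the first order obstruction to moving $E$ into nearby fibres. By Lemma \ref{lem.curves} this map is $\rho\,d\bar f$ followed by a complex linear isomorphism, so it is onto. In both cases $D_\varphi$ is surjective.

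Scaling the off-diagonal part of $D_\varphi$ to zero deforms it to a complex linear operator. Hence the moduli space of spheres of class $E$ is oriented by the above sequence and the complex orientations of its terms. That is, it is $Z$, oriented as the zero set of $\bar f$.

\smallskip
\emph{Step 4: associativity.}
Define classes in $H^2(P)$ by
\[
a=G_0+G_1+G_2,\qquad b=G_0-2G_1+G_2,\qquad c=-G_0 .
\]
They satisfy
\begin{equation}\label{eq.values}
a(A)=b(A)=0,\qquad a(e)b(e)=-2,\qquad c(e)=0,\qquad c(E)=1 .
\end{equation}
In $X$ we have $a\cdot b=-1+2-1=0$, and so $ab=0$ in $H^4(M)$. The part of $N$ over the complement of $D_0$ retracts to a fibre. Therefore $ab\in H^4(P)$ is represented by a form with compact support in $O_0$. By (d) and (Q2),
\begin{equation}\label{eq.ab}
\langle ab,x,x'\rangle_A=0\qquad\text{for all }x,x'.
\end{equation}

The product $c\beta$ is a class on $M$, since $c$ is supported in the core. Extend it to $P$ and multiply by the top class of the last factor $T^m$. Call the result $t$. Integrating $t$ over the spheres of class $e$ in $O$ gives the zero class, because $c(e)=0$. Integrating it over the spheres of class $E$ gives a class $\hat t$ with $\int_Z\hat t=\pm\int_{Z_0}\beta$.

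Consider the sum $\Phi_A(x_1,x_2,x_3,x_4)$ of (Q1). The class $A$ has area one. So in a non-zero term one of $A',A''$ has area zero, and by (a) it equals $jE$ with $j\geq0$.

For $j\geq1$ all stable maps of class $jE$ lie in a compact subset $K\subset O$. By (Q2), a class $(x*x')_{jE}$ pairs to zero with $H_c^*(P\setminus K)$. By Poincar\'e duality it vanishes on $P\setminus K$, and so it has a representative with compact support in $O$. Now (c) and (Q2) show that all terms with $j\geq2$ vanish. We are left with
\begin{align*}
\Phi_A(x_1,x_2,x_3,x_4)={}&\langle x_1x_2,x_3,x_4\rangle_A+\langle x_1,x_2,x_3x_4\rangle_A\\
&+\langle(x_1*x_2)_E,x_3,x_4\rangle_e+\langle(x_1*x_2)_e,x_3,x_4\rangle_E .
\end{align*}

First take $(x_1,x_2,x_3,x_4)=(a,c,b,t)$. The first two terms vanish by the divisor axiom, as $b(A)=a(A)=0$. The third vanishes by (Q2), since $(a*c)_E$ is supported in $O$ and $t$ integrates to zero over the spheres of class $e$. The fourth vanishes because $c(e)=0$ gives $(a*c)_e=0$. Hence
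\[
\Phi_A(a,c,b,t)=0 .
\]

Now take $(a,b,c,t)$. The first term vanishes by \eqref{eq.ab}, the second because $a(A)=0$, and the third because $c(e)=0$. In the fourth, $(a*b)_e$ has degree two, since $c_1(e)=1$. To evaluate it on $E$, represent the Poincar\'e dual in $P$ of the class $E$ by a form supported in $O$. By (e), (Q2) and \eqref{eq.values},
\[
(a*b)_e(E)=\langle \mathrm{PD}(E),a,b\rangle_e=(E\cdot e)\,a(e)\,b(e)=-2 .
\]
Applying (Q2) to the class $E$, with all of $P$ as the open set, we get
\[
\Phi_A(a,b,c,t)=(a*b)_e(E)\;c(E)\int_Z\hat t=\mp2\int_{Z_0}\beta .
\]
By (Q1) the two values of $\Phi_A$ are equal. So $\int_{Z_0}\beta=0$.
\end{proof}

\begin{proof}[Proof of \ref{thm.rank}]
By Serre \cite{Serre}, every integral cohomology class of odd degree $2d-3$ on a finite complex has a non-zero multiple which is pulled back from $S^{2d-3}$. Apply this to $(S^{k+1}\times B)/(\{s_0\}\times B)$. It follows that the image of $\deg$ spans $H^{2d-4-k}(B)$. By Proposition \ref{prop.essential}, $\deg$ factors through the group $\gamma(\Pi)$. So this group has rank at least $b_{2d-4-k}(B)$. By Proposition \ref{prop.null} it consists of Hofer-null classes.
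\end{proof}

\begin{proof}[Proof of \ref{thm.main}]
We use Theorem \ref{thm.rank} with $d=3$ and $k=1$, so we need $b_1(B)>0$. Let $S$ be a rational elliptic surface with an integral K\"ahler form, and let $F\subset S$ be a smooth fibre. For $n\geq3$ take
\[
Y=S\times\CP^1\times\CP^{n-3},\qquad B=F\times\{\mathrm{pt}\}\times\CP^{n-3}.
\]
The normal bundle is trivial and $b_1(B)=2$. Blowing up does not change the fundamental group, so $M_3(Y,B)$ is simply connected. It has dimension $2n$.

Now let $Y'$ be a closed connected symplectic $6$-manifold with rational class. Rescale so that the class $[\omega]$ is integral. By Donaldson \cite{Donaldson}, for large $j$ there is a connected symplectic hypersurface dual to $j[\omega]$. For large $j'$ it contains a connected symplectic surface $B'$ dual to $j'[\omega]$. Take $j$ and $j'$ even. The normal bundle of $B'$ in $Y'$ has degree $(j+j')\,\omega(B')=2\nu$ for a positive integer $\nu$. By the adjunction formula, $B'$ has positive genus when $j'$ is large.

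Blow up $\nu$ points of $B'$ with small rational sizes, using Darboux charts in which $B'$ is a complex line. Each blow-up lowers the degree of the normal bundle by two. So in the resulting manifold $Y$ the proper transform $B$ of $B'$ has trivial normal bundle, and $M_3(Y,B)$ is the required blow-up.
\end{proof}

\begin{proof}[Proof of \ref{thm.balls}]
Apply Theorem \ref{thm.rank} with $d=3$, $k=2$ and $B$ a point. A based sphere whose derivative has Hofer norm at most $\eta$ lies within distance $\pi\eta$ of the identity.
\end{proof}

\begin{proof}[Proof of \ref{thm.karea}]
Put $k=n-1$. If $n$ is odd, take $Y=\CP^2$, $B$ a point and $d=(n+3)/2$. If $n$ is even, take $Y=\CP^2\times T^2$, $B=\{\mathrm{pt}\}\times T^2$ and $d=(n+4)/2$. In both cases $b_{2d-4-k}(B)>0$, so we can choose $f$ with $\gamma(f)$ of infinite order.

The fibrations $Q_\rho(f)\to S^n$ have the same clutching class, so they are all isomorphic to one fibration $Q$. By Proposition \ref{prop.null}, $Q$ has connections of arbitrarily small curvature. So does its pull-back by a smooth map $W\to S^n$ which collapses the complement $W_0$ of an open ball.

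It remains to see that the pull-back is non-trivial. Let $\alpha:S^{n-1}\to W_0$ be the inclusion of the boundary. If the pull-back were trivial, then by the Puppe sequence the classifying map $S^n\to B\Symp(M)$ of $Q$ would factor through the suspension $\Sigma\alpha$. As $W$ is oriented, $\alpha$ is zero in homology. So is the adjoint $S^{n-1}\to W_0\to\Omega\Sigma W_0$ of $\Sigma\alpha$. The rational Hurewicz map of a connected loop space is injective, by the Cartan--Serre theorem. Hence $\Sigma\alpha$ has finite order in $\pi_n(\Sigma W_0)$. Then $\gamma(f)$ would have finite order, a contradiction.
\end{proof}

\end{document}
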